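# Scaling limits of planar maps with shortcuts through their large faces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take a large Boltzmann planar map of index $\alpha\in(1,2)$, and allow a jump between two corners of a face, $j$ steps apart along its boundary, at cost $j^\beta$. These distances interpolate between the primal and the dual geometry of the map. For every $\beta$ with $\max(0,\alpha-\frac32)<\beta<\frac12$, we prove that they have a unique and universal scaling limit, which we construct explicitly. Filling the faces with discs then produces a two-parameter family of random geodesic spheres, whose Hausdorff dimension $\alpha/\beta$ takes every value in $(2,\infty)$. We also prove the conjecture of Curien, Miermont and Riera that the faces of the stable gasket form a connected graph.

## 1. Introduction

The maps with large faces of Le Gall and Miermont [LGM] are a first step towards the geometry of maps carrying a critical statistical model. They are what remains of an $O(N)$-decorated map once the interiors of its loops are erased [BBG]. Their scaling limits for the graph distance, the stable carpets and gaskets, were identified by Curien, Miermont and Riera [CMR].

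In the decorated map, however, the faces are filled with surfaces through which geodesics can travel. If these surfaces offer shortcuts at all scales, the graph distance of the carpet disappears in the limit and another metric replaces it. We determine this metric when the cost of crossing a face follows a power law.

**The model.** Fix $\alpha\in(1,2)$. Let $w$ be the Boltzmann measure on rooted bipartite maps in which a face of degree $2k$ has weight $q_k$. We assume that $\mathbf q$ is strictly non-generic of exponent $\alpha$, as are all the examples of [CMR, §7.2]. That is, $\mathbf q$ is admissible and critical, and $q_k\sim \mathrm{cst}\,(4z)^{-k}k^{-\alpha-1/2}$, where $2z$ is the total weight of pointed maps.

Let $\mathfrak M_n$ be a Boltzmann map with $n$ vertices. Its large faces have degree of order $L=L_n:=(\mathfrak s_{\mathbf q}n)^{1/\alpha}$, with $\mathfrak s_{\mathbf q}$ the constant of [CMR]. The main theorem of [CMR] is the Gromov–Hausdorff–Prokhorov convergence
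$$\big(V(\mathfrak M_n),L^{-1/2}d_{\rm gr},\mathrm{vol}\big)\xrightarrow{(d)}(\mathcal S,D,\mathrm{Vol})\tag{1.1}$$
towards the $\alpha$-stable carpet or gasket, a compact space of dimension $2\alpha$.

A **chord** is a pair of corners of the same face. Its **span** is the distance between them along the boundary of that face. A **chain** is a sequence of chords, each starting at the vertex where the previous one ends. We write $d_\beta(u,v)$ for the least cost of a chain from $u$ to $v$, when a chord of span $j$ costs $j^\beta$. Thus $d_1=d_{\rm gr}$, while $d_0$ counts the faces visited. Throughout the paper,
$$\max(0,\alpha-\tfrac32)<\beta<\tfrac12 .\tag{1.2}$$

More generally, let a chord of span $j$ in a face of degree $k$ cost $\psi(k,j)$, where
$$C^{-1}j^\beta\le\psi(k,j)\le Cj^\beta,\qquad k^{-\beta}\psi(k,j)\to\rho(s)\ \text{ as }k\to\infty,\ j/k\to s\in[0,\tfrac12].\tag{1.3}$$
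We write $d^\psi$ for the resulting distance.

**Theorem 1.1 (Scaling limit).** *There is a metric $\mathcal D$ on $\mathcal S$, whose construction depends only on $\alpha,\beta,\rho$, such that, jointly with (1.1),*
$$\big(V(\mathfrak M_n),L^{-\beta}d^\psi,\mathrm{vol}\big)\xrightarrow[n\to\infty]{(d)}(\mathcal S,\mathcal D,\mathrm{Vol})$$
*for the Gromov–Hausdorff–Prokhorov topology. Almost surely, $\mathcal D$ and $D$ define the same topology, and $(\mathcal S,\mathcal D)$ has Hausdorff dimension $\alpha/\beta$.*

Now fill each face of degree $k$ with a Euclidean disc of circumference $k$, equipped with the length element $\max(1,\mathrm{dist}(x,\partial))^{\beta-1}|dx|$. These discs lie between the flat ones ($\beta=1$) and the hyperbolic ones ($\beta=0$). Call the resulting surface $\Sigma_n$.

**Theorem 1.2 (Spheres of every dimension).** *The surfaces $L^{-\beta}\Sigma_n$ converge in distribution, for the Gromov–Hausdorff topology, to a geodesic space $\Sigma_{\alpha,\beta}$ whose law depends only on $(\alpha,\beta)$. Almost surely it is homeomorphic to the $2$-sphere and has Hausdorff dimension $\alpha/\beta$.*

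The next statement is conjectured in [CMR, §8.3].

**Theorem 1.3 (The graph of faces).** *For $\alpha\in(1,\frac32)$, almost surely, any two faces of the stable gasket are joined by a finite sequence of faces in which consecutive ones touch.*

The range (1.2) is the natural one. Above it, $d_\beta\le d_{\rm gr}=o(L^\beta)$. Below it, $L^\beta$ is smaller than the scale $L^{\alpha-3/2}$ of the dual distances [BC].

**Definition of the limit.** The space $\mathcal S$ is a quotient $\Pi:[0,1]\to\mathcal S$ built from a stable excursion $X$ and a label process. Let $\tau_i$ be the jump times of $X$ and $\Delta_i$ the jumps. The boundary of the $i$-th face is the closed curve
$$\gamma_i(s)=\Pi\big(\inf\{r\ge\tau_i:X_r=X_{\tau_i}-s\Delta_i\}\big),\qquad s\in\mathbb R/\mathbb Z .$$
We say that $\gamma_i(s)$ and $\gamma_i(s')$ are joined by a chord of span $\Delta_i|s-s'|$ and cost $\Delta_i^\beta\rho(|s-s'|)$.

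Let $\mathcal D_N(x,x')$ be the infimal cost of a finite sequence of moves from $x$ to $x'$, where a move is either a chord or a **gap** between arbitrary points $a,a'$, of cost $N\,D(a,a')$. Then
$$\mathcal D:=\lim_{N\to\infty}\uparrow\mathcal D_N .$$
Equivalently, $\mathcal D(x,x')$ is the supremum of $f(x)-f(x')$ over the Lipschitz functions $f$ on $(\mathcal S,D)$ whose increment along each chord is at most its cost.

The proof of Theorem 1.1 has three steps.

**1. Estimates up to logarithms.** In Section 3 we show that $d_\beta$ and $d_{\rm gr}^{2\beta}$ agree up to large powers of a logarithm. Every vertex is cheaply connected to a big face, and few pieces of big faces meet a given ball. The chaining argument that combines these facts is modelled on the a priori bounds of [LG, Mi, CMR].

**2. A small power of the logarithm.** In Section 4 we reduce the upper bound to $r^{2\beta}(\log\frac1r)^{1-3\beta/2}$ for points at rescaled graph distance $r$. We explore a $d_\beta$-ball in about $\log\frac1r$ layers and show that most layers make progress for the graph distance.

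**3. Uniqueness.** Every subsequential limit is at least $\mathcal D$. For the converse, the gaps of an optimal sequence for $\mathcal D_N$ must be repaired. Since $\mathcal D_N$ is monotone and bounded, these gaps cost only about $1/\log N$ for suitable $N$. Step 2 is strong enough to repair them at vanishing cost (Section 5).

Theorems 1.2 and 1.3 are proved in Sections 6 and 7.

**Related work and open questions.** The dual distances were studied by Budd and Curien [BC] and by Kammerer [Ka], whose description of first-passage geodesics we use. The analogue of the graph of faces for conformal loop ensembles appears in [KKMT]. Polynomial regimes of long-range and degree-dependent first-passage percolation in Euclidean space were found in [CD, KLLS], and a monotone cut-off was used to build random metrics on hierarchical graphs in [KKT]. The preprint [OA] establishes the convergence of Fortuin–Kasteleyn maps to the Liouville quantum gravity metrics of [GM].

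We do not treat the endpoints of (1.2). Nor do we treat the $O(N)$ model itself, whose random fillings are not expected to satisfy the uniform bounds (1.3).

## 2. Preliminaries

We put $\theta=\alpha-\frac12$, so that $\max(0,\theta-1)<\beta<\frac12<\theta$. The constants $c,C$, and those implicit in $\lesssim$, depend only on the model unless indicated otherwise. Balls refer to $d_{\rm gr}$.

### 2.1 Mobiles

We use the Bouttier–Di Francesco–Guitter bijection [BDG], as presented in [CMR, §7]. A pointed map $(\mathfrak m,v_*)$ is coded by a mobile. Its black vertices are the faces, and its white vertices are the vertices other than $v_*$. Labels are distances to $v_*$, up to a shift.

Around a face, labels move by $\pm1$. The white neighbours of its black vertex are the corners from which the label steps down. The **Schaeffer bound** states that two white corners with labels $l,l'$ are at graph distance at most $l+l'-2l''+2$, where $l''$ is the least label between them in the contour of the mobile.

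Let $v_0,\dots,v_{n-2}$ be the white vertices of the mobile of $\mathfrak M_n$, in depth-first order. Put $\pi_n(v_i)=\Pi(i/(n-1))$, and send $v_*$ to the image of one of its neighbours. The precise form of (1.1) [CMR, §§7.3, 7.4, 9] is the following. In a suitable coupling, almost surely, the white Łukasiewicz path multiplied by $2/L$ converges to $X$, the labels divided by $L^{1/2}$ converge uniformly, and
$$\sup_{u,v}\big|L^{-1/2}d_{\rm gr}(u,v)-D(\pi_nu,\pi_nv)\big|\to0.\tag{2.1}$$

A **free mobile** is an unconditioned Galton–Watson mobile with root label $0$. It has $m$ white vertices with probability $\asymp m^{-1-1/\alpha}$. Its **depth** is minus its least label. Call it **$r$-rich** if it has at least $r^{2\alpha}$ white vertices, a black vertex with at least $r^2$ children, and all its labels in $[-Cr,Cr]$. For a suitable $C$ and large $r$,
$$\mathbb P(\text{depth}\ge r)\asymp r^{-2},\qquad \mathbb P(r\text{-rich})\gtrsim r^{-2}.\tag{2.2}$$

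The lower bounds follow from the convergence above, applied to sizes in $[Ar^{2\alpha},2Ar^{2\alpha}]$ with $A$ large. For the upper bound, the invariance principle for forests [LGM, Theorem 1] shows that the least label of $\lfloor r^2\rfloor$ free mobiles, divided by $r$, is tight. Hence $(1-\mathbb P(\text{depth}\ge Ar))^{\lfloor r^2\rfloor}\ge\frac12$ for some $A$.

### 2.2 Maps with a boundary

Let $W^{(p)}$ be the total weight of maps whose root face has half-degree $p$, this face carrying no weight. Let $W^{(p)}_m$ be the weight of those with $m$ vertices, and $W_\bullet^{(p)}$ the weight of pointed ones. We write $\mathbb P_p$ for the Boltzmann law on these **pointed** maps, and $o$ for the root vertex. We have [Bu, BC, Cu]
$$W^{(p)}\asymp(4z)^pp^{-\theta-1},\qquad W^{(p)}_\bullet=\tbinom{2p}{p}z^p\asymp(4z)^pp^{-1/2}.$$

Plant the mobile at the root face. Under $\mathbb P_p$, the labels around this face form a uniform $\pm1$ bridge, and its $p$ down-steps carry independent free mobiles. In particular,
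$$\mathbb P_p(\#V>x^\alpha)\lesssim p/x.\tag{2.3}$$

**Lemma 2.1.** *For large $m$ and all $p\geq 1$, we have $W_m^{(p)}\lesssim m^{-1}\sum_{m'\ge m}W^{(p)}_{m'}$.*

*Proof.* Let $Y$ be the unconditioned Łukasiewicz walk. The cyclic lemma gives
$$W^{(p)}_{m+1}=W^{(p)}_\bullet\,\frac{p}{m(m+1)}\,\mathbb P(Y_m=-p).$$
Split the walk in two halves. Apply the Chernoff bound to a half that descends by $p/2$, and the local limit theorem to the other (both are recalled in [CMR, §11.2]). This gives $\mathbb P(Y_m=-p)\lesssim m^{-1/\alpha}\exp(-cp\,m^{-1/\alpha})$.

The local limit theorem also gives $\mathbb P(Y_{m'}=-p)\gtrsim (m')^{-1/\alpha}$ for large $m'\ge p^\alpha$. Sum over $m'$ between $m\vee p^\alpha$ and twice this value. ∎

We first work under $\mathbb Q_n=w(\cdot\mid\#V\ge n)$. The conditioning event has weight $\asymp L^{-\alpha-1}$. Let $\mathcal R_A$ be the event that there are at most $An$ vertices and edges, and that the largest half-degree lies in $[L/A,AL]$. Then $\liminf_n\mathbb Q_n(\mathcal R_A)\to1$ as $A\to\infty$, and likewise for $\mathfrak M_n$. For the edges, this holds because each white vertex has a geometric number of black children.

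For a set $\mathcal A$ of pointed rooted maps, let $N_{\mathcal A}$ count the choices of a root corner and of a vertex that put a given map in $\mathcal A$. Re-rooting invariance and the bound $q_pW_\bullet^{(p)}\lesssim p^{-\alpha-1}$ give
$$\mathbb Q_n[N_{\mathcal A};\mathcal R_A]\lesssim A\,L^{2\alpha+1}\sum_pp^{-\alpha-1}\,\mathbb P_p(\mathcal A\cap\mathcal R_A).\tag{2.4}$$

### 2.3 Peeling and ancestral faces

We use the edge-peeling of [Bu]; see also [BC, §2] and [Cu]. An explored submap consists of faces glued along the edges already peeled. Its holes have simple, vertex-disjoint boundaries. The map is recovered by gluing into each hole a map with a boundary, its **filling**.

Peeling an edge of a hole of half-perimeter $s$ has two possible outcomes. It may reveal a face of half-degree $m$, which changes $s$ into $s+m-1$. It may also glue the edge to another one, which creates two holes whose half-perimeters sum to $s-1$.

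Put
$$\nu(m-1)=q_m(4z)^{m-1}\quad(m\ge1),\qquad \nu(-j-1)=2W^{(j)}(4z)^{-j-1}\quad(j\ge0).$$
Then $\nu$ is a probability measure, and $\nu(k)\asymp|k|^{-\theta-1}$ for large $|k|$. Under $\mathbf P_x$, let $S$ be the $\nu$-walk started at $x$ and killed at its first entrance time $\zeta$ in $\mathbb Z_{\le0}$. The function $x4^{-x}\binom{2x}{x}\asymp\sqrt x$ is harmonic for this killed walk [Bu].

The walk therefore reaches $[R,\infty)$ with probability $\lesssim(x/R)^{1/2}$. From any point of $[R,2R)$, it dies in one step with probability $\gtrsim R^{-\theta}$. Hence
$$\mathbf E_x\#\{i<\zeta:S_i\in[R,2R)\}\lesssim R^\theta(1\wedge x/R)^{1/2}.\tag{2.5}$$
Summing over dyadic $R$, we get
$$\mathbf E_x\sum_{i<\zeta}(S_i\vee K)^{-\theta-1}\lesssim K^{-1}(1\wedge x/K)^{1/2}.\tag{2.6}$$

Now explore the whole map from its root face, peeling every hole at an independent uniform edge. The **parent** of a face $g$ is the face whose edge was peeled when $g$ was revealed. It shares an edge with $g$. Let $\mu(g)$ be the list of half-degrees of the strict ancestors of $g$, root face excluded.

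Given the walk $S$, **mark** each step $S_i-S_{i-1}=m-1\ge0$ independently with probability $(2m-1)/(2S_i)$, and call $m$ the size of the mark. Let $\mu_i$ be the list of sizes of the marks up to time $i$. The next lemma is a first-moment form of the description of geodesics in [Ka].

**Lemma 2.2.** *For $F\ge0$, summing over the non-root faces $g$ of half-degree at least $K$, we have*
$$\mathbb E_p\Big[\sum_gF(\mu(g));\,\#V\le M\Big]\lesssim M\,p^{1/2}K^{-\theta}\;\mathbf E_p\sum_{i<\zeta}F(\mu_i)(S_i\vee K)^{-\theta-1}.$$

*Proof.* On $\{\#V\le M\}$, the law of the map is at most $M/W_\bullet^{(p)}$ times its unpointed weight. Each $g$ is revealed at the end of a unique sequence of nested holes, with half-perimeters $S_0=p,\dots,S_i$. Sum over the fillings of the holes left aside and of the final hole. If $g$ has half-degree $m$, the total weight is
$$(4z)^p\prod_{r\le i}\nu(S_r-S_{r-1})\cdot\nu(m-1)\,(4z)^{-(S_i+m-1)}W^{(S_i+m-1)}.$$
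It remains to sum over $m\ge K$ and to identify the ancestors.

Trace the last peeled edge backwards through these holes. Whenever the traced edge belongs to the face just revealed, that face is an ancestor, and we continue with the edge whose peeling revealed it. The peeled edges have independent uniform positions, so the traced edges do too. A face of half-degree $m$ revealed at step $r$ owns $2m-1$ of the $2S_r$ edges of the hole. This gives the law of the marks. ∎

## 3. Estimates up to logarithms

In this section $T$ is large, $\ell=\log T$, and $K\ge T^5$ is an integer. A face is **big** if its half-degree is at least $K$. A **$K$-arc** consists of $K$ consecutive sides of a big face, and two arcs are disjoint if they have no side in common.

A map is **$(K,T)$-good** if the following hold.

- **(a)** The ends of any chord of span $j$ are at graph distance at most $Cj^{1/2}(\log(T+TK/j))^{2/3}$.
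- **(b)** Every vertex of a big face has at least $K^\alpha/\ell^3$ vertices within graph distance $\ell K^{1/2}$.
- **(c)** Every vertex is within $d_\beta$-distance $\ell^2K^\beta$ of a big face or of the root face.
- **(d)** For integers $1\le\lambda\le T$, no ball of radius $\lambda K^{1/2}$ contains more than $(\lambda\ell)^7$ disjoint $K$-arcs.

**Proposition 3.1.** *For $p\le TK$, we have $\mathbb P_p(\text{not good},\ \#V\le(TK)^\alpha)\lesssim1/T$.*

*Proof.* Put $y_J=(\log(T+TK/J))^{4/3}$.

**Properties (a) and (b).** We quantify the covering of a face used in [CMR, §8.4]. Consider $J$ consecutive sides of a face of half-degree at least $J$. Their label increments have bounded density with respect to simple random walk. Their down-steps carry independent free mobiles, except at the parent of the black vertex. Attach fictitious free mobiles to the other corners.

Let $1\le y\le J$ and $h=(J/y)^{1/2}$. Cut the arc at the parent corner, and at every corner whose mobile has depth greater than $h$. By (2.2), there are $O(y)$ pieces, except with probability $e^{-y}$.

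Consider a piece on which the labels have oscillation $O_i$. By the Schaeffer bound, its interior down-step corners are within distance $2(O_i+h)+2$ of one another. Its runs of up-steps have length at most $O_i$. So its diameter is $\lesssim O_i+h$.

The cuts are independent of the labels. For simple random walk, the $O_i$ are independent given the cuts, and $\mathbb Ee^{O_i/h}\le4e^{2J_i/h^2}$ for a piece of length $J_i$. Hence $\sum O_i\lesssim yh$, except with probability $O(e^{-y})$. Outside an event of probability $O(e^{-y})$, the arc therefore has diameter $\lesssim(Jy)^{1/2}$. This bound is trivial when $y>J$.

Cover each face of half-degree at least $J$ by consecutive arcs of length $J$. Count the arcs of the root face, and those of the faces whose parent in the mobile is among the first $(TK)^\alpha$ white vertices. Their expected number is $\lesssim TK/J+(TK/J)^\alpha$. Take $y=y_J$ and sum over dyadic $J$ to get (a).

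For $J=K$, such an arc carries at least $K/4$ free mobiles, except with probability $O(e^{-cK})$. By (2.2), one of them is $(K/y_K)^{1/2}$-rich, except with probability $e^{-cy_K}$. The Schaeffer bound and (a) then give (b).

**Property (c).** Fix a dyadic $J\in[2,2K]$, and call a mark large if its size is at least $J$. The large marks cut the killed walk into stretches. The cost of a stretch is the sum of $m^\beta$ over the sizes $m$ of its other marks.

From position $s$, the expected cost of the next step is at most
$$\sum_{m<J}\nu(m-1)\,m^\beta(1\wedge m/s)\lesssim\begin{cases}s^{\beta-\theta},&s\le J,\\ J^{\beta+1-\theta}/s,&s>J.\end{cases}$$
Here we used $\theta-1<\beta<\theta$. By (2.5) and $\beta>0$, the steps from positions $s\le J$ contribute $\lesssim J^\beta$ in total. From $s>J$, the next step is a large mark with probability $\gtrsim J^{1-\theta}/s$. So these steps also contribute $\lesssim J^\beta$ before the stretch ends.

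These bounds are uniform in the starting point, and one step costs at most $J^\beta$. By the Markov property, a stretch costs more than $yJ^\beta$ with probability $\lesssim e^{-cy}$.

Pick $\eta\in(\theta-\frac12,\theta\wedge1)$. A step from $[R,2R)$ is a large mark with probability $\lesssim J^{-\theta}(1\wedge J/R)^\eta$. By (2.5), the expected number of stretches is $\lesssim1+(p/J)^{1/2}$.

Apply Lemma 2.2 with threshold $J/2$, and use (2.6) from the time at which the cost of a stretch first exceeds $y_JJ^\beta$. Outside an event of probability
$$\lesssim(TK/J)^\alpha(1+p/J)\,e^{-cy_J},$$
each face of half-degree at least $J/2$ is then joined to the root face, or to a face of half-degree at least $J$, through ancestors whose half-degrees satisfy $\sum m^\beta\le y_JJ^\beta$. These probabilities sum to $O(1/T)$.

Crossing a face of half-degree $m$ costs at most $m^\beta$. Starting from any face and climbing through the dyadic scales, we reach a big face or the root face at cost $\sum_J(1+y_J)J^\beta\le\ell^2K^\beta$.

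**Property (d).** We first treat the ball of radius $r=3\lambda\ell K^{1/2}\le K/2$ around $v_*$. As in [CMR, §4.2], the idea is that each arc with low labels has a chance of producing a still lower label.

Fix a level $b$, and call a label low if it is at most $b+2r$. Let $h(l)$ be the probability that a free mobile started from label $l$ stays above $b-r$. For a white vertex $v$, put
$$H_v=\big\lfloor\tfrac8K\#\{\text{grandchildren of $v$ with low label}\}\big\rfloor,\qquad R_v=\prod_{u\text{ grandchild of }v}h(l_u).$$
Then $\mathbb E[R_v\mid l_v]=h(l_v)$ for $l_v>b$. By (2.2), we have $R_v\le e^{-\kappa H_v}$ with $\kappa=cK/r^2$. Since $K$ is large, (2.2) also gives $h(l_v)\ge e^{-\kappa/2}$ for $l_v>b$.

Define $\chi$ by $e^\chi=\cosh(\kappa/4)$, so that $\chi\asymp(\lambda\ell)^{-4}$. For $l_v>b$ and $R_v>0$,
$$e^{\chi H_v}R_v^{1/2}\le R_v^{1/2}\cosh\Big(\tfrac12\log\frac{h(l_v)}{R_v}\Big)=\frac{h(l_v)+R_v}{2h(l_v)^{1/2}}.$$
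The outer inequality also holds when $R_v=0$, and the right side has mean $h(l_v)^{1/2}$.

Reveal the offspring of the white vertices one at a time, stopping if a label at most $b$ appears. The product of $e^{\chi\sum H_v}$, over the vertices treated, and of $\prod h(l_u)^{1/2}$, over the vertices waiting, is a supermartingale. Include in the sum the analogous count for the $p$ roots of the forest. Since $\chi\le\kappa/2$, the initial value is at most $1$. Hence
$$\mathbb P_p\Big(\text{all white labels exceed }b,\ \sum H_v\ge H\Big)\le e^{-\chi H}.$$

Take $b\in r\mathbb Z$ with $b\le l_{v_*}<b+r$. A $K$-arc in the ball has low labels and at least $(K-r)/2\ge K/4$ down-steps. So the number of disjoint $K$-arcs in the ball is at most $\sum H_v$.

By (2.2) and the maximal inequality for the bridge, $\mathbb P_p(|l_{v_*}|>xr)\lesssim T/x^2$. Take $x=e^{\chi H/2}$ and sum over the remaining values of $b$. The ball contains $H=(\lambda\ell)^7$ disjoint $K$-arcs with probability $\lesssim Te^{-c\ell^3}$.

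Finally, suppose that (b) holds and that (d) fails for $\lambda$. Then at least $K^\alpha/\ell^3$ vertices are centres of such a ball of radius $r$. Given the map, $v_*$ is uniform. This event therefore has probability $\lesssim T^{\alpha+1}\ell^3e^{-c\ell^3}$, and we sum over $\lambda$. ∎

**Corollary 3.2.** *In a good map:*

- **(e)** *a chain of cost at most $\lambda K^\beta$, with $\lambda\ge1$, stays within graph distance $(\lambda\ell)^CK^{1/2}$ of its origin;*
- **(f)** *$d_{\rm gr}(u,v)\le K^{1/2}$ implies $d_\beta(u,v)\le\ell^CK^\beta$.*

*Proof.* The chords in (e) have span at most $\lambda^{1/\beta}K$. By (a) and $\beta<\frac12$, their ratio of displacement to cost is $\lesssim\ell(\lambda^{1/\beta}K)^{1/2-\beta}$. This proves (e).

For (f), cut the boundary of each big face into pieces of length in $[K,2K)$. If the root face is not big, count it as one more piece. Using (c), attach to each vertex of a geodesic from $u$ to $v$ a piece within $d_\beta$-distance $\ell^2K^\beta$. By (e), (a) and (d), at most $\ell^C$ distinct pieces occur. Each has $d_\beta$-diameter at most $(2K)^\beta$, and consecutive ones are at distance at most $2\ell^2K^\beta+1$. Erasing loops in the sequence of pieces proves (f). ∎

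## 4. A sharper modulus of continuity

In this section $t$ is a large integer, and $k$ is large in terms of $t$. We fix $\varepsilon=\beta/4$.

### 4.1 One layer

**Lemma 4.1.** *Fix an integer $A\geq1$. For all $p\ge1$, with $\mathbb P_p$-probability at least $1-t^{-A}$, every vertex within graph distance $k^{1/2}$ of the first $k$ sides of the root face is within $d_\beta$-distance $t^\varepsilon k^\beta$ of $o$.*

*Proof.* Put $R=tk^{1/2}$, $J=kt^{2A+4}$, $p_0=Jt^{A+1}$ and $T=t^{4A+6}$.

If $p\le p_0$, the map is $(k,T)$-good with probability $1-O(t^{-A-1})$, by (2.3) and Proposition 3.1. The claim then follows from (f). By (a) and (e), all the vertices and chains involved lie in the ball of radius $R$ around $o$.

Let $p>p_0$. Sampling with and without replacement are close in total variation. We can therefore couple $\mathbb P_p$ and $\mathbb P_{p_0}$ so that, with probability $1-O(J/p_0)$, the bridges and mobiles agree within $J$ steps of the root corner.

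With probability $1-O(R/\sqrt J)$, this window contains, on each side of the root, a down-step corner with label below $-2R$. Cut along the chains of successors issued from these two corners. The part between the cuts is determined by the encoding in the window, so it is the same in both maps. The cuts have labels below $-2R$, and thus avoid the ball of radius $R$ around $o$. The two balls coincide, together with their chords and spans, and the conclusion passes from $p_0$ to $p$. ∎

### 4.2 Many layers

**Proposition 4.2.** *For $p\le ke^{t^2/2}$,*
$$\mathbb P_p\Big(d_{\rm gr}(o,v_*)\le\tfrac t2k^{1/2},\ \ d_\beta(o,v_*)>3t^{1+\varepsilon}k^\beta\Big)\le t^{-t/3}.$$

*Proof.* Put $b=2t^\varepsilon k^\beta$. Peel towards $v_*$, filling in at once the holes that do not contain it. At stage $i\ge1$, peel edges of the hole as long as one of them has an endpoint joined to $o$, within the explored part, by a chain of cost at most $ib$.

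Let $\mathfrak h_i$ be the filling of the hole after stage $i$, with $\mathfrak h_0$ the whole map. Given the exploration, $\mathfrak h_i$ has law $\mathbb P_{p'}$, where $p'$ is its half-perimeter. On the event in the statement, the exploration has not ended by stage $t$.

Call **entrance** a boundary vertex of the hole that is an endpoint of a peeled edge. For $i=0$, the only entrance is $o$. We use three facts.

1. Entrances satisfy $d_\beta(o,\cdot)\le ib+1$. For $i\ge1$, all the vertices of $\mathfrak h_i$ satisfy $d_\beta(o,\cdot)>ib$. Indeed, a chain from $o$ uses only explored faces until it first meets the hole.
2. A path of edges can enter $\mathfrak h_i$ only at an entrance, since distinct holes share no vertex.
3. Suppose that $v$ is joined to an entrance by a chain of cost $x$ in the map $\mathfrak h_i$, where chords of the root face of $\mathfrak h_i$ are allowed. Then $d_\beta(o,v)\le ib+1+x$. Indeed, between two consecutive entrances the boundary of the hole runs along a single explored face. So we may restart the chain from the last entrance that one of its root-face chords passes over.

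**Progress.** Let $F_i$ be the event that some vertex of $\mathfrak h_i$, within distance $k^{1/2}$ of an entrance in $\mathfrak h_i$, has $d_\beta(o,\cdot)>(i+1)b$. By considering the first such vertex along a path, we see that $F_i$ is known after stage $i+1$.

Let $r_i$ be the graph distance in $\mathfrak h_i$ from $v_*$ to the entrances. By facts 1 and 2, a path realizing $r_i$ enters $\mathfrak h_{i+1}$ for the last time at an entrance. So $r_{i+1}\le r_i$, and $r_{i+1}\le r_i-k^{1/2}$ unless $F_i$ occurs. On the event in the statement, at least $t/2$ of $F_0,\dots,F_{t-1}$ therefore occur.

Cover the entrances greedily by $N_i$ boundary arcs of length $k$, each starting at an entrance. All but the last are disjoint. By fact 3 and Lemma 4.1, the conditional probability of $F_i$ is at most $N_it^{-A}$. Hence at least $t/2$ of the events $F_i\cap\{N_i\le t^{A-1}\}$ occur with probability at most $2^tt^{-t/2}$.

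**The number of arcs.** Stop at the first $i<t$ such that $N_i>t^{A-1}$, if there is one. By symmetry, with conditional probability at least $\frac12$, at least half of the steps of the bridge of $\mathfrak h_i$ on the disjoint arcs are down-steps. By (2.2), with conditional probability at least $\frac14$, these arcs carry at least $ct^{A-1}$ mobiles that are $k^{1/2}$-rich.

This gives $ct^{A-1}$ distinct faces of half-degree at least $k$. Each is within graph distance $Ck^{1/2}$ of a vertex with $d_\beta(o,\cdot)\le tb$.

Take $T=e^{t^2}$. If the map is $(k,T)$-good, then (e), (a) and (d) allow at most $t^C$ such faces, with $C$ independent of $A$. Choose $A>C+1$. Then
$$\mathbb P_p\big(\exists i<t:N_i>t^{A-1}\big)\le4\,\mathbb P_p(\text{not good})\lesssim e^{-t^2/2},$$
by (2.3) and Proposition 3.1. Adding the two bounds completes the proof. ∎

### 4.3 Back to maps with $n$ vertices

Define
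$$\Gamma_n=\max_{\text{chords}}\frac{d_{\rm gr}(\text{ends})}{j^{1/2}(\log(2+L/j))^{2/3}},\qquad \Omega_n(t)=L^{-\beta}\max\{d_\beta(u,v):d_{\rm gr}(u,v)\le e^{-t}L^{1/2}\},$$
where $j$ is the span of the chord. Put $a=1-3\beta/2$.

**Proposition 4.3.** *For the maps $\mathfrak M_n$, the variables $\Gamma_n$ are tight, and*
$$\lim_{t_0\to\infty}\ \sup_{t_1}\ \limsup_{n\to\infty}\ \mathbb P\big(\Omega_n(t)>t^ae^{-2\beta t}\text{ for some integer }t\in[t_0,t_1]\big)=0.$$

*Proof.* **Under $\mathbb Q_n$.** Work on $\mathcal R_A$. Take $K=\lfloor e^{-4t}L\rfloor$ and $T=e^{5t}$, with $t$ large and then $n$ large. By (2.4) and Proposition 3.1, the map rooted on a largest face is $(K,T)$-good, except with probability $O_A(e^{-5t})$. Property (a) gives the tightness of $\Gamma_n$.

Suppose that the map is good and that $u,v$ witness $\Omega_n(t)>t^ae^{-2\beta t}$. By (a)–(f), there are $K$ corners $x$ of big faces near $u$, and $K^\alpha/(5t)^3$ vertices $x'$ near $v$. Here "near" means within graph distance $t^CK^{1/2}$ and $d_\beta$-distance $t^CK^\beta$.

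Rooted at $x$ and pointed at $x'$, the map realizes the event of Proposition 4.2 for $k=\lceil16t^{-2}e^{-2t}L\rceil$, because $1+\varepsilon-2\beta<a$. By (2.4) and Markov's inequality, this has probability
$$O_A\big(t^3(L/K)^{2\alpha+1}t^{-t/3}\big).$$
Both error terms are summable in $t$. Letting $A\to\infty$ proves the proposition under $\mathbb Q_n$.

**Exact size.** Fix a small $\eta>0$ and put $r=\eta L^{1/2}$. Given $B,t_0,t_1$, call a vertex $u$ bad in either of the following cases:

- a chord from $u$ has its ends farther apart than $Bj^{1/2}(\log(2+L/j))^{2/3}$, and this threshold is at most $r$;
- for some $t\in[t_0,t_1]$, a vertex within graph distance $e^{-t}L^{1/2}$ of $u$ is not joined to $u$ by any chain of cost at most $t^ae^{-2\beta t}L^\beta$ that stays in the ball of radius $r$ around $u$.

When $\Gamma_n$ is bounded, cheap chains have small diameter, as in (e). So the first part shows that $\limsup_n\mathbb Q_n(\text{there is a bad vertex})\to0$ as $B,t_0\to\infty$, uniformly in $t_1$. It suffices to transfer this estimate to $\mathfrak M_n$. The chords whose threshold exceeds $r$ are then handled by the tightness of $L^{-1/2}\mathrm{diam}(\mathfrak M_n)$.

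Since $\mathrm{Vol}$ has full support, (1.1) lets us choose $\eta$, and then $\xi>0$, such that the following holds with probability as close to $1$ as we wish:

- the diameter of $\mathfrak M_n$ exceeds $8r$;
- it has at most $Cn$ edges;
- every ball of radius $r$ contains at least $\xi n$ vertices.

On this event, if there is a bad vertex, a uniformly chosen root falls within distance $r$ of one with probability $\gtrsim\xi$.

Peel, in all holes, the edges having an endpoint within explored graph distance $2r$ of the root vertex. The resulting submap determines whether there is a bad vertex within distance $r$ of the root. One of its fillings contains a ball of radius $r$, hence at least $\xi n$ vertices.

Apply Lemma 2.1 to replace this filling by one that is at least as large. The new map has at least $n$ vertices and still has a bad vertex. At most $1+1/\xi$ of its holes can be the modified one. Since $w(\#V=n)\asymp n^{-1}w(\#V\ge n)$, the probability that $\mathfrak M_n$ satisfies the three properties above and has a bad vertex is at most $C_\xi\,\mathbb Q_n(\text{there is a bad vertex})$. ∎

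## 5. Identification of the limit

It suffices to prove Theorem 1.1 along some subsequence of an arbitrary subsequence. By Proposition 4.3 and Skorokhod's theorem, we may assume that, almost surely, the convergences of Section 2.1 hold, $\Gamma_n$ is bounded, and $\limsup_n\Omega_n(t)\le t^ae^{-2\beta t}$ for all large $t$. Constants may now be random.

### 5.1 Convergence of the faces

**Lemma 5.1.** *Along a further subsequence, the faces of degree of order $L$ correspond bijectively to the jumps of $X$, and their degrees divided by $L$ converge to the $\Delta_i$. If $u_n$ is the corner at relative position $s_n\to s$ on the $i$-th face, then $\pi_nu_n\to\gamma_i(s)$.*

*Proof.* For a white vertex of a free mobile, let $\xi'$ count its grandchildren, omitting those of its largest black child. If $\xi'>\eta L$, then either it has more than $\log^2n$ black children, or two of them have more than $\eta L/\log^2n$ children each. So $\mathbb P(\xi'>\eta L)=o(1/n)$.

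By the cyclic lemma and the local limit theorem, $\max\xi'/L\to0$ in probability in $\mathfrak M_n$, hence almost surely along a subsequence. Each macroscopic jump of the Łukasiewicz path thus comes from exactly one macroscopic face.

Labels are $O(L^{1/2})$, so the $m$-th down-step of this face occurs at position $2m+O(L^{1/2})$. As $\Gamma_n$ is bounded, we may assume that $u_n$ is a child of the black vertex, of relative rank tending to $s$.

This child is visited when the Łukasiewicz path first descends to the corresponding level. Let $r$ be a limit point of the rescaled visit times. Just before any jump time $\tau$, the process $X$ takes values below $X_{\tau-}$ [CMR, §2.1]. So either $r=\tau_i$ and $s=0$, or $r$ is not a jump time. In both cases,
$$X_r=\inf_{[\tau_i,r]}X=X_{\tau_i}-s\Delta_i.$$
All such times are identified in the looptree coded by $X$, hence in $\mathcal S$. Thus $\Pi(r)=\gamma_i(s)$. ∎

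In particular the curves $\gamma_i$ are continuous, and a chord of $\mathcal S$ of span $j$ satisfies
$$D(\text{ends})\le Cj^{1/2}(\log(2+1/j))^{2/3}.\tag{5.1}$$

### 5.2 Proof of Theorem 1.1

By the bound on $\Omega_n$ and the Arzelà–Ascoli argument, every subsequence has a further one along which
$$\sup_{u,v}\big|L^{-\beta}d^\psi(u,v)-\widetilde{\mathcal D}(\pi_nu,\pi_nv)\big|\to0$$
for some continuous pseudo-metric $\widetilde{\mathcal D}$ on $\mathcal S$. When $D$ is small,
$$\widetilde{\mathcal D}\le C\,\omega(D),\qquad\omega(r):=r^{2\beta}(\log 1/r)^{a}.\tag{5.2}$$
By Lemma 5.1 and (1.3), the $\widetilde{\mathcal D}$-distance between the ends of a chord is at most its cost. We show that $\widetilde{\mathcal D}=\mathcal D$.

**Lower bound.** Fix $N$. Since $\Gamma_n$ is bounded and $\beta<\frac12$, there is $\eta>0$ such that every chord of span at most $\eta L$ satisfies
$$N\,L^{-1/2}d_{\rm gr}(\text{ends})\le L^{-\beta}\cdot\text{cost}.$$
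An optimal chain has boundedly many longer chords. Along a subsequence, they converge to chords of $\mathcal S$, together with their costs. Each run of short chords can be replaced by a gap at no greater limiting cost. Hence $\widetilde{\mathcal D}\ge\mathcal D_N$. It follows that $\mathcal D\le\widetilde{\mathcal D}<\infty$.

**Upper bound.** Fix $x,x'\in\mathcal S$. For real $t$, put
$$\kappa=e^{-t},\qquad N(t)=\kappa^{\beta-1/2},\qquad f(t)=\mathcal D_{N(t)}(x,x'),\qquad\delta=\frac{\log t}{t}.$$
The function $f$ is non-decreasing and bounded. So, for any fixed $B$, there are arbitrarily large $t$ with
$$f(t)-f(t-B\log t)\le\delta.\tag{5.3}$$
Indeed, along a sequence defined by $t_{i}=t_{i+1}-B\log t_{i+1}$, the sum of $(\log t_i)/t_i$ diverges.

For such a $t$, take a sequence of moves from $x$ to $x'$ of cost at most $f(t)+\delta$, with parameter $N(t)$. Call a chord long if its span exceeds $\kappa t^{1/\beta}$. There are $O(\kappa^{-\beta}/t)$ long chords.

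Now lower the parameter to $N(t-B\log t)$ and replace every other chord by a gap. If $B$ is large enough, (5.1) shows that every move except the long chords loses at least half of its cost. By (5.3), the gaps and the other chords of the original sequence therefore cost at most $4\delta$ in total.

Return to the original sequence, and put $\sigma=\frac23/(\frac12-\beta)$. By (5.1), a chord of span at most $\kappa t^{-\sigma}$ has displacement at most $C/N(t)$ times its cost. Turn these chords into gaps, and merge consecutive gaps. The number of gaps is now at most $M$, and their total $D$-length is at most $G$, where
$$M=C\delta\,\kappa^{-\beta}t^{\sigma\beta},\qquad G=C\delta\,\kappa^{1/2-\beta}.$$

The function $\omega$ is concave and increasing near $0$. By (5.2), the sum of the $\widetilde{\mathcal D}$-distances across the gaps is at most
$$CM\,\omega(G/M)\le CM^{1-2\beta}G^{2\beta}t^a\le C\delta\,t^{4\beta/3+a}=Ct^{-\beta/6}\log t.$$
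The remaining chords cost at most $f(t)+\delta$. Letting $t\to\infty$ gives $\widetilde{\mathcal D}(x,x')\le\mathcal D(x,x')$.

**Conclusion.** All limit points equal $\mathcal D$, so the uniform convergence holds without extraction. The maps $\pi_n$ have asymptotically dense images and push $\mathrm{vol}$ to measures converging to $\mathrm{Vol}$.

By (5.1), a sequence of moves of total cost $s$ has displacement at most $Cs^{1/(2\beta)}(\log(2+1/s))^{2/3}+s/N$. Together with (5.2), this gives
$$\frac{D^{2\beta}}{C\log(2+1/D)}\le\mathcal D\le CD^{2\beta}\log(2+1/D).$$
Thus $\mathcal D$ is a metric with the same topology as $D$, and the Gromov–Hausdorff–Prokhorov convergence follows. The same bounds show that its Hausdorff dimension is $2\alpha/(2\beta)$. ∎

## 6. Filling the faces

*Proof of Theorem 1.2.* Let $\mathbb D_\beta$ be the closed disc of circumference $1$ with length element $\mathrm{dist}(x,\partial)^{\beta-1}|dx|$. Let $\rho(s)$ be the distance between two boundary points at arc distance $s$.

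Multiplied by $k^{-\beta}$, the disc filling a face of degree $k$ is $\mathbb D_\beta$ with its density truncated on a collar of width $1/k$. Radial projection out of this collar does not increase truncated lengths. The two metrics therefore differ by $O(k^{-\beta})$.

The distance $\psi(k,j)$ between two corners is $\asymp j^\beta$. For the upper bound, travel at a depth of order $j$. For the lower bound, note that a path is at depth at most $u$ after Euclidean length $u$. So (1.3) holds.

**Convergence.** On vertices, the metric of $\Sigma_n$ is at most $d^\psi$. It is itself an infimum over chains whose chords may end inside edges. Such a chord, of real span $j$, costs $\gtrsim j\wedge j^\beta$, and its displacement along the edges is at most $j$. The lower bound of Section 5.2 therefore applies without change. The rescaled metric on vertices converges to $\mathcal D$.

Define $\Sigma_{\alpha,\beta}$ by gluing a copy of $\Delta_i^\beta\,\mathbb D_\beta$ to $(\mathcal S,\mathcal D)$ along each $\gamma_i$. This does not change distances on $\mathcal S$, because $\mathcal D$ is at most the cost of each chord.

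In both $\Sigma_n$ and $\Sigma_{\alpha,\beta}$, the distance between points of two discs is obtained by minimizing over exit points on their boundaries, and comparing with the internal distance if the discs coincide. Discs of perimeter at most $\eta L$ have rescaled diameter $O(\eta^\beta)$, and the finitely many others converge by Lemma 5.1. This proves the Gromov–Hausdorff convergence.

The limit is geodesic, as a limit of compact geodesic spaces. The open discs have dimension $2<\alpha/\beta$, so its dimension is $\alpha/\beta$.

**Topology.** We use the following consequence of Moore's theorem, proved for all $\alpha$ in [CMR, §8.2]. There is a closed equivalence relation $\approx$ on $\mathbb S_2$ whose quotient is a sphere. There are also disjoint open sets $U_i\subset\mathbb S_2$, the faces of the stable lamination, which are convex in a chart. Their points are singletons for $\approx$. The quotient of $E=\mathbb S_2\setminus\bigcup U_i$ is $\mathcal S$.

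On $\partial U_i$, the projection $\Psi:E\to\mathcal S$ has the form $\gamma_i\circ g_i$. Here $g_i:\partial U_i\to\mathbb R/\mathbb Z$ is the monotone map of degree one that collapses the sides of $U_i$.

Take polar coordinates on $U_i$, and lift $g_i$ to a non-decreasing function. The formula
$$(r,u)\mapsto\big(r,\ (1-r)u+r\,g_i(u)\big)$$
extends $g_i$ continuously to $\overline{U_i}$, and maps $U_i$ homeomorphically onto the open disc. This extends $\Psi$ to a surjection $\mathbb S_2\to\Sigma_{\alpha,\beta}$. It is continuous because the diameters of the discs tend to $0$, and its fibres are exactly the classes of $\approx$. Hence $\Sigma_{\alpha,\beta}$ is homeomorphic to $\mathbb S_2/\!\approx$. ∎

Every $d>2$ occurs as a dimension: take $1<\alpha<\min(\frac32,\frac d2)$ and $\beta=\alpha/d$.

## 7. The graph of faces in the dense phase

*Proof of Theorem 1.3.* Here $\frac12<\theta<1$. Fix $\delta,\eta\in(0,1)$ and put $K=\delta L_n$. Call a face large if its half-degree is at least $K$. Call a face, or a mark, tiny if its half-degree, or its size, is less than $\eta K$. We show that the ancestors of a large face are unlikely to include a tiny one.

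We have $\sum_{m<\eta K}m\,\nu(m-1)\lesssim(\eta K)^{1-\theta}$, and the function $s\mapsto s^{-1}(1\wedge s/K)^{1/2}$ is decreasing. By (2.5),
$$\mathbf E_p\sum_{\text{tiny marks }r}(1\wedge S_r/K)^{1/2}\lesssim(\eta K)^{1-\theta}\sum_{R\text{ dyadic}}R^{\theta-1}(1\wedge R/K)^{1/2}\lesssim\eta^{1-\theta}.$$

Apply Lemma 2.2 with $F$ equal to the number of tiny marks, and use (2.6) after each of them. The $\mathbb P_p$-probability that $\#V\le M$ and that some large face has a tiny ancestor other than the root is
$$\lesssim MK^{-\alpha}(p/K)^{1/2}\eta^{1-\theta}.$$

Let $\mathcal B$ be the event that some two large faces are not joined by any sequence of adjacent faces none of which is tiny. Re-rooting on one of these two faces, (2.4) gives $\mathbb Q_n(\mathcal B\cap\mathcal R_A)\le C_{A,\delta}\,\eta^{1-\theta}$. Hence
$$\lim_{\eta\to0}\limsup_n\mathbb Q_n(\mathcal B)=0.\tag{7.1}$$

Suppose that, with probability $p_0>0$, two faces of $\mathcal S$ with $\Delta_i,\Delta_{i'}>3\delta$ lie in different components of the graph of faces. By Lemma 5.1, for $m\in[n,2n]$, the faces of $\mathfrak M_m$ that are not tiny converge to finitely many faces of $\mathcal S$. Two such faces that are adjacent infinitely often have limits that touch. By Fatou's lemma,
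$$\liminf_n\ \min_{n\le m\le2n}\mathbb P(\mathfrak M_m\in\mathcal B)\ge p_0$$
for every $\eta$. Since $\mathbb Q_n(\#V\le2n)$ is bounded below, this contradicts (7.1). As $\delta$ is arbitrary, the graph of faces is almost surely connected. ∎

## References

[BBG] G. Borot, J. Bouttier, E. Guitter. A recursive approach to the O(n) model on random maps via nested loops. *J. Phys. A* 45, 2012.

[BC] T. Budd, N. Curien. Geometry of infinite planar maps with high degrees. *Electron. J. Probab.* 22, 2017.

[BDG] J. Bouttier, P. Di Francesco, E. Guitter. Planar maps as labeled mobiles. *Electron. J. Combin.* 11, 2004.

[Bu] T. Budd. The peeling process of infinite Boltzmann planar maps. *Electron. J. Combin.* 23, 2016.

[CD] S. Chatterjee, P. S. Dey. Multiple phase transitions in long-range first-passage percolation on square lattices. *Comm. Pure Appl. Math.* 69, 2016.

[CMR] N. Curien, G. Miermont, A. Riera. The scaling limit of planar maps with large faces. arXiv:2501.18566.

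[Cu] N. Curien. *Peeling Random Planar Maps.* Lecture Notes in Math. 2335, Springer, 2023.

[GM] E. Gwynne, J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for γ ∈ (0,2). *Invent. Math.* 223, 2021.

[Ka] E. Kammerer. Scaling limit of first passage percolation geodesics on planar maps. arXiv:2412.02666.

[KKMT] E. Kammerer, K. Kavvadias, J. Miller, Y. Tian. The conformally invariant metric on CLE₄ I: subsequential limits of the non-simple CLE graph metric. arXiv:2609.04138.

[KKT] M. Khristoforov, V. Kleptsyn, M. Triestino. Stationary random metrics on hierarchical graphs via (min,+)-type recursive distributional equations. arXiv:1310.6116.

[KLLS] J. Komjáthy, J. Lapinskas, J. Lengler, U. Schaller. Four universal growth regimes in degree-dependent first passage percolation on spatial random graphs I. arXiv:2309.11840.

[LG] J.-F. Le Gall. Uniqueness and universality of the Brownian map. *Ann. Probab.* 41, 2013.

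[LGM] J.-F. Le Gall, G. Miermont. Scaling limits of random planar maps with large faces. *Ann. Probab.* 39, 2011.

[Mi] G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* 210, 2013.

[OA] OpenAI. Metric-measure limits of subcritical FK and spanning-tree planar maps. Preprint, github.com/openai/math, 2026.
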